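\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Optimal windows for localization operators]{Optimal windows for time-frequency localization operators: from ellipses to triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the norm of time-frequency localization operators when both the set $\Omega$ and the window are free to vary. If $|\Omega|$ is small, we prove in every dimension that the Faber--Krahn inequality of Nicola and Tilli holds for all windows, with equality only for Gaussians and ellipsoids. Above an explicit threshold, equal to $4$ in dimension one, this is false. For large convex sets in the plane we find the optimal rate: the least energy that a short-time Fourier transform can have outside a convex set of area $s$ is $e^{-(\cc+o(1))s}$, where $\cc=1.2922\ldots$, whereas the Gaussian window gives $e^{-s}$. Triangles are the only convex shapes that achieve this rate. The proof bounds the rate of every convex set by the solution of a Monge--Amp\`ere equation.
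\end{abstract}

\maketitle

\section{Introduction}

Given a window $g\in L^2(\R^d)$ with $\|g\|_2=1$, the short-time Fourier transform of $f\in L^2(\R^d)$ is
\[
\V_gf(x,\omega)=\int_{\R^d}f(t)\overline{g(t-x)}e^{-2\pi i\omega\cdot t}\,dt,\qquad x,\omega\in\R^d .
\]
The map $\V_g:L^2(\R^d)\to L^2(\R^{2d})$ is an isometry. The \emph{time-frequency localization operator} with weight $F$, which goes back to Berezin \cite{berezin} and Daubechies \cite{daubechies}, is $L_{F,g}=\V_g^*F\V_g$. The standard window is the Gaussian $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$, and this paper asks whether it is the best one. In the introduction we take $d=1$.

Under a single $L^p$ constraint on the weight, it is.

\begin{teo}[Lieb \cite{lieb}, dual form]\label{th:lieb}
Let $p\in(1,+\infty)$. For every normalized window $g$,
\[
\|L_{F,g}\|\le\Big(\frac{p-1}{p}\Big)^{\frac{p-1}{p}}\|F\|_p ,
\]
and equality holds for $g=\varphi$ and a suitable Gaussian weight.
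\end{teo}

For the window $\varphi$ much more is known.

\begin{teo}[Nicola--Tilli \cite{NT1,NT2}]\label{th:NT}
If $\|f\|_2=1$ and $\Omega\subset\R^2$ has finite measure, then
\begin{equation}\label{eq:NT}
\int_\Omega|\V_\varphi f|^2\le1-e^{-|\Omega|},
\end{equation}
with equality for $f=\varphi$ and centred discs. If $F\in L^p(\R^2)$, $1\le p<+\infty$, and $\mu(t)=|\{|F|>t\}|$, then
\begin{equation}\label{eq:NT2}
\|L_{F,\varphi}\|\le\int_0^{+\infty}(1-e^{-\mu(t)})\,dt .
\end{equation}
\end{teo}

From \eqref{eq:NT2}, Nicola and Tilli \cite{NT2} obtained the optimal estimate for $F\in L^p\cap L^\infty$, and Riccardi \cite{riccardi} the one for $F\in L^p\cap L^q$. Inequality \eqref{eq:NT} has been made quantitative \cite{GGRT} and extended to sums of eigenvalues \cite{abreu}. All these results concern the Gaussian window, for which $\V_\varphi f$ is an entire function up to a fixed factor and a reflection. Theorem \ref{th:lieb} suggests that they might hold for every window. The quantity that decides this is
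\[
\Lambda(\Omega)=\sup_{\|g\|_2=1}\|L_{\chi_\Omega,g}\|=\sup_{\|f\|_2=\|g\|_2=1}\int_\Omega|\V_gf|^2 .
\]
Theorem \ref{th:lieb} gives non-optimal bounds for $\Lambda$ (see \cite[Section 3.3]{grochenig}), and a nonzero $\V_gf$ never has support of finite measure \cite{janssen}. When $f=g$ and $\Omega$ is fixed, optimizers exist \cite{NRT}, and Nicola \cite{nicola} recently proved that they are Gaussian if $\Omega$ is a centred ball.

We show that the answer depends on the size of $\Omega$. By a \emph{generalized Gaussian} we mean a function in $L^2$ that is the exponential of a complex quadratic polynomial.

\begin{teo}\label{th:A}\
\begin{enumerate}
\item[(i)] There is $s_1>0$ such that, if $0<|\Omega|\le s_1$ and $\|f\|_2=\|g\|_2=1$, then
\[
\int_\Omega|\V_gf|^2\le1-e^{-|\Omega|}.
\]
Equality holds if and only if $g$ is a generalized Gaussian, $f$ is a multiple of a time-frequency shift of $g$, and $\Omega$ is, up to a null set, a super-level set of $|\V_gf|$ (an ellipse).
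\item[(ii)] For every $s>4$ there is a convex set $\Omega$ with $|\Omega|=s$ and $\Lambda(\Omega)>1-e^{-s}$.
\end{enumerate}
\end{teo}

For large sets the Gaussian does not even give the right exponential rate. To state the result we let
\[
\Cl(\theta)=\sum_{n\ge1}\frac{\sin n\theta}{n^2}=-\int_0^\theta\log\Big|2\sin\frac\tau2\Big|\,d\tau,\qquad
\cc=\frac4\pi\Cl\Big(\frac\pi3\Big)=\frac6\pi\Cl\Big(\frac{2\pi}3\Big)=1.2922\ldots
\]

\begin{teo}\label{th:B}\
\begin{enumerate}
\item[(i)] For every $\eta>0$, every convex set $\Omega\subset\R^2$ of sufficiently large area satisfies
\[
1-\Lambda(\Omega)\ge e^{-(\cc+\eta)|\Omega|}.
\]
\item[(ii)] There is an absolute constant $C$ such that every triangle $\Omega$ with $|\Omega|\ge1$ satisfies
\[
1-\Lambda(\Omega)\le C|\Omega|^9e^{-\cc|\Omega|}.
\]
\item[(iii)] If a convex body $K$ is not a triangle, there is $c_K<\cc$ such that $1-\Lambda(RK)\ge e^{-c_K|RK|}$ for all large $R$.
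\end{enumerate}
\end{teo}

The window in (ii) is explicit and compactly supported, see \eqref{eq:H}. Parts (i) and (iii) come from an uncertainty principle for each convex body $K\subset\R^2$. Let $v_K$ be the convex (Aleksandrov) solution of
\[
\det D^2v=1\ \text{ in the interior of }K,\qquad v=0\ \text{ on }\partial K,
\]
and let $m(K)=-\min v_K$.

\begin{teo}\label{th:C}
For every convex body $K\subset\R^2$,
\[
\limsup_{R\to+\infty}\frac{-\log(1-\Lambda(RK))}{R^2}\le2\pi\,m(K).
\]
\end{teo}

This bound is attained for ellipses, where $2\pi m(K)=|K|$, and for triangles, where $2\pi m(K)=\cc|K|$. We do not know whether it is attained for every $K$. Two other questions remain open. The number $s_1$ comes from a compactness argument, and we do not know whether one can take $s_1=4$. We also do not know whether non-convex sets can improve on the rate $\cc$.

Section \ref{sec:main} contains the proofs, including that of Theorem \ref{th:A} in every dimension. In Section \ref{sec:cor} we return to general weights and show in particular that the optimal estimate of \cite{riccardi}, unlike Lieb's, does not extend to all windows.

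\section{Main results and proofs}\label{sec:main}

We identify $(x,\omega)$ with $z=x+i\omega\in\C^d$, write $\xi\cdot z$ for the real scalar product, and let $W_zf(t)=e^{2\pi i\omega\cdot(t-x/2)}f(t-x)$. Then
\[
|\V_gf(z)|=|\langle f,W_zg\rangle|,\qquad W_zW_{z'}=e^{\pi i(\omega\cdot x'-x\cdot\omega')}W_{z+z'} .
\]
We use the following standard facts \cite{folland,grochenig}.
\begin{itemize}
\item Time-frequency shifts of $f$ and $g$ translate $|\V_gf|$. Applying one metaplectic operator to both composes $|\V_gf|$ with a linear symplectic map. We call these operations \emph{symmetries}.
\item The map $h\mapsto\int h(z)W_z\,dz$ is unitary from $L^2(\R^{2d})$ onto the Hilbert--Schmidt operators. It sends $\langle f,W_zg\rangle$ to the rank-one operator $\langle\cdot,g\rangle f$.
\item In terms of the Hermite functions $h_\alpha$,
\begin{equation}\label{eq:coh}
\varphi_z:=W_z\varphi=e^{-\pi|z|^2/2}\sum_\alpha\frac{(\sqrt\pi z)^\alpha}{\sqrt{\alpha!}}h_\alpha .
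\end{equation}
\end{itemize}
Given $s>0$, we set
\[
r=(d!\,s)^{1/d},\qquad B=\{\pi|z|^2\le r\},\qquad G(s)=\int_Be^{-\pi|z|^2}dz,\qquad\kappa=\frac d{d+1}.
\]
Thus $|B|=s$, the mean of $\pi|z|^2$ on $B$ is $\kappa r$, and $G(s)=1-e^{-s}$ when $d=1$.

\begin{teo}\label{th:d}
Let $d\ge1$.
\begin{enumerate}
\item[(i)] There is $s_d>0$ such that $\int_\Omega|\V_gf|^2\le G(|\Omega|)$ whenever $\Omega\subset\R^{2d}$, $0<|\Omega|\le s_d$ and $\|f\|_2=\|g\|_2=1$. Equality holds if and only if $g$ is a generalized Gaussian, $f$ is a multiple of a time-frequency shift of $g$, and $\Omega$ is, up to a null set, a super-level set of $|\V_gf|$.
\item[(ii)] If $s>(2d+2)^d/d!$, there are normalized Schwartz functions $f,g$ and a set $\Omega$ of measure $s$ such that $\int_\Omega|\V_gf|^2>G(s)$. For $d=1$ the set can be taken convex.
\end{enumerate}
\end{teo}

\subsection{Small sets}
We begin with two estimates on the function $p(z)=\|a-W_zb\|_2$, where $a,b\in L^2(\R^d)$.

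\begin{lem}\label{lem:p}\
\begin{enumerate}
\item[(a)] If $E\subset B$ and $|E|\ge\frac78|B|$, then for every $L>0$
\[
\sup_{|z|\le L\sqrt r}p(z)\le C_{L,d}\Big[\Big(\fint_Ep^2\Big)^{1/2}+r\|b\|_2\Big].
\]
\item[(b)] If $r$ is small enough, depending only on $d$, and $b\perp\varphi$, then $\fint_Bp^2\ge r\|b\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $P$ be the quantity in square brackets. By Chebyshev's inequality, $p\le CP$ on a set $E'\subset B$ with $|E'|\ge\frac34|B|$. Then $E'-E'\supset cB$ for some $c=c(d)>0$. For $z=z_1-z_2$ with $z_1,z_2\in E'$ we have
\[
\|W_zb-b\|\le\|W_{z_1}b-W_{z_2}b\|+Cr\|b\|\le CP .
\]
Since $\|W_{nz}b-b\|\le n\|W_zb-b\|$, this extends to $|z|\le L\sqrt r$ with a larger constant. Finally, $p(z)\le p(z_1)+\|W_{z_1}b-b\|+\|W_zb-b\|$ for any $z_1\in E'$.

(b) Suppose that the claim fails along a sequence $r\to0$, with $\|b\|=1$. The operators $M_\rho=\fint_{\pi|z|^2\le\rho}W_z\,dz$ are self-adjoint, compact and norm-continuous in $\rho>0$. For $n\in\mathbb N$ we have $\|W_{2nz}b-b\|\le n(p(z)+p(-z))$, and so
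\[
2-2\langle M_{4n^2r}b,b\rangle=\fint_B\|W_{2nz}b-b\|^2dz\le4n^2r .
\]
Choosing $n$ so that $4n^2r\to\rho$, we see that a weak limit point $b_\infty\perp\varphi$ satisfies $2-2\langle M_\rho b_\infty,b_\infty\rangle\le\rho$ for every $\rho>0$. Hence $\|b_\infty\|=1$ and $\fint_{\pi|z|^2\le\rho}\|W_zb_\infty-b_\infty\|^2\le\rho$. We divide by $\rho$ and let $\rho\to0$. Fatou's lemma gives
\[
2\pi\big(\|t\,b_\infty\|^2+\|\omega\,\widehat{b_\infty}\|^2\big)\le d+1 .
\]
The left-hand side is the quadratic form of the harmonic oscillator, which is at least $d+2$ on unit vectors orthogonal to $\varphi$. This is a contradiction.
\end{proof}

We also need the following consequence of the stability theorem of Figalli and Jerison \cite{FJ}. There is $\eta_d>0$ such that every compact $A\subset\R^{2d}$ of positive measure satisfies
\begin{equation}\label{eq:FJ}
|A+A|\le(1+\eta_d)2^{2d}|A|\quad\Longrightarrow\quad|A|\ge\tfrac34|\operatorname{conv}A| .
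\end{equation}

\begin{proof}[Proof of Theorem \ref{th:d}(i)]
Call $(f,g)$ a \emph{Gaussian pair} if it is as in the equality statement. Symmetries reduce such a pair to $(\varphi,\varphi)$, up to phases, and then the claim is clear because $|\V_\varphi\varphi|^2=e^{-\pi|z|^2}$.

Suppose therefore that along a sequence $s\to0$, whose index we omit, there are normalized pairs $(f,g)$, none of them Gaussian, and sets $\Omega$ of measure $s$ such that $u=|\V_gf|^2$ satisfies
\begin{equation}\label{eq:hyp}
\int_\Omega u\ge G(s),\qquad\text{and hence}\qquad\int_\Omega(1-u)\le\kappa rs .
\end{equation}
We may assume $\inf_\Omega u\ge\sup_{\Omega^c}u$. We pass freely to subsequences.

\emph{Choice of a symplectic frame}: Let $\delta(z)=(1-|\langle g,W_zg\rangle|^2)^{1/2}$ and $\varrho(z)=(1-u(z))^{1/2}$. For unit vectors $f_1,f_2$, the number $(1-|\langle f_1,f_2\rangle|^2)^{1/2}$ is $2^{-1/2}$ times the Hilbert--Schmidt distance between the corresponding projections. Thus $\delta$ is even and subadditive, and
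\[
|\varrho(z)-\varrho(z')|\le\delta(z-z')\le\varrho(z)+\varrho(z').
\]
Let $A_t=\{\delta\le t\}$ and $t_0=2\sqrt{2r}$. By \eqref{eq:hyp}, the set $E=\{\varrho^2\le2r\}$ has measure at least $s/2$. Since $E-E\subset A_{t_0}$, the Brunn--Minkowski inequality gives $|A_{t_0}|\ge2s$. The set $\{\varrho^2\le18r\}$ contains a translate of $A_{t_0}$, so
\begin{equation}\label{eq:18}
\varrho^2\le18r\quad\text{on }\Omega .
\end{equation}

Since $A_t+A_t\subset A_{2t}$, the ratio $|A_t|/t^{2d}$ is nondecreasing along $t=2^jt_0$. It is at least $c>0$ for $j=0$. It is at most $C$ as long as $t\le1/2$, because $|A_{1/2}|\le\frac43\|\V_gg\|_2^2=\frac43$. So for some $j$ bounded in terms of $d$, the set $A_t$ satisfies the hypothesis of \eqref{eq:FJ}. It then fills three quarters of its convex hull, and therefore $A_{2t}\supset A_t-A_t\supset c\operatorname{conv}A_t$.

By John's theorem, $\delta\le C\sqrt r$ on a centred ellipsoid of measure at least $cr^d$. By Williamson's theorem, after a symmetry this ellipsoid is $\{\sum_k|z_k|^2/\rho_k^2\le r\}$, with $\prod_k\rho_k\ge c$. Subadditivity gives
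\[
\delta(z)\le C\sqrt r+C\Big(\sum_k|z_k|^2/\rho_k^2\Big)^{1/2}.
\]
Translation and modulation by $1/\sqrt2$ in the $k$-th variable anticommute, so $g$ cannot be an approximate eigenvector of both. Hence $\rho_k\le C$ for all $k$, and consequently $\rho_k\ge c$ for all $k$. We have proved that
\begin{equation}\label{eq:lip}
\delta(z)\le C(|z|+\sqrt r).
\end{equation}

\emph{The windows converge to a Gaussian}: We have
\begin{equation}\label{eq:cos}
\delta(0,\omega)^2=\iint|g(t)|^2|g(t')|^2\big(1-\cos(2\pi\omega\cdot(t-t'))\big)\,dt\,dt' ,
\end{equation}
and the analogous formula for $\delta(x,0)$ and $\hat g$. Averaging over small balls and using \eqref{eq:lip}, we find that the densities $|g|^2$ and $|\hat g|^2$ are tight after suitable time-frequency shifts. By the Riesz--Kolmogorov criterion, $g\to g_\infty$ in $L^2$, and so $\delta\to\delta_\infty$ uniformly on $\R^{2d}$.

Since $\delta_\infty(z)\le C|z|$, formula \eqref{eq:cos} and Fatou's lemma show that $|g_\infty|^2$ and $|\widehat{g_\infty}|^2$ have finite variance. Therefore $\delta_\infty(z)^2=Q(z)+o(|z|^2)$, where $Q(z)$ is the variance in the state $g_\infty$ of the generator of $\tau\mapsto W_{\tau z}$. By Williamson's theorem and Heisenberg's inequality, $\det Q\ge\pi^{2d}$, with equality only if $g_\infty$ is a generalized Gaussian.

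Fix $\eps>0$. If $\eta$ is small, then eventually $\delta^2\ge(1-\eps)Q$ on the shell $\eta/2\le|z|\le\eta$. Since $\delta(z)\ge\delta(nz)/n$, the same holds on the whole ball $|z|\le\eta$. Moreover $\delta_\infty$ is bounded away from zero outside this ball, so \eqref{eq:18} shows that eventually the ball contains $\Omega-\Omega$. In a Hilbert space, the mean square distance from any point is at least the variance. Thus, if $z_\Omega$ is the barycentre of $\Omega$,
\[
\kappa rs\ge\int_\Omega\varrho^2\ge\frac1{2s}\iint_{\Omega\times\Omega}\delta(z-z')^2\ge(1-\eps)\int_\Omega Q(z-z_\Omega)\ge(1-\eps)\frac{(\det Q)^{\frac1{2d}}}{\pi}\,\kappa rs .
\]
Hence $\det Q=\pi^{2d}$, and $g_\infty$ is a generalized Gaussian.

\emph{Normalization}: For each $g$ of the sequence, choose a normalized generalized Gaussian whose scalar product with $g$ has maximal modulus. It exists because such Gaussians tend weakly to zero when their parameters degenerate. By a symmetry we may assume that it is $\varphi$. Next, shift $f$ so that $|\langle f,\varphi_z\rangle|$ is maximal at $z=0$. Both maxima tend to $1$, by the previous step and \eqref{eq:18}. After multiplying by constants,
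\[
f=\varphi+a,\qquad g=\varphi+b,\qquad\|a\|+\|b\|\to0,
\]
where, by stationarity, $a\perp h_\alpha$ for $|\alpha|\le1$ and $b\perp h_\alpha$ for $|\alpha|\le2$. Now $u=|\langle f,W_zg\rangle|^2/n_0$, with $n_0=\|f\|^2\|g\|^2\to1$.

Since $u\to e^{-\pi|z|^2}$ uniformly, \eqref{eq:18} gives $\sup_\Omega|z|\to0$. The component of $f$ along the Hermite functions of degree one vanishes. For small $z$, that of $W_zg$ has norm at least $c|z|-C|z|\|b\|$. So $\varrho(z)\ge c|z|$ for small $z$, and by \eqref{eq:18} we have $\Omega\cup B\subset\{|z|\le L\sqrt r\}$ for a fixed $L$. All the estimates below are uniform on this ball.

\emph{Expansion of the spectrogram}: Let $p$ be as in Lemma \ref{lem:p}, and put
\[
\gamma=e^{-\pi|z|^2/2},\qquad\ell=\langle a,W_z\varphi\rangle+\langle\varphi,W_zb\rangle,\qquad w=\langle a,W_zb\rangle .
\]
Then $\langle f,W_zg\rangle=\gamma+\ell+w$, and
\begin{equation}\label{eq:exp}
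\begin{aligned}
n_0(\gamma^2-u)={}&\gamma^2p^2+\big(\|a\|^2\|b\|^2-|w|^2\big)-2\gamma(1-\gamma)\Re w\\
&-(1-\gamma^2)\|a\|^2\|b\|^2-2\gamma\Re\ell-2\Re(\bar\ell w)-|\ell|^2 .
\end{aligned}
\end{equation}
The second term on the right lies between $0$ and $\|b\|^2p^2$. The part of $a$ of degree two has norm at most $\|a-b\|=p(0)$, so \eqref{eq:coh} gives
\begin{equation}\label{eq:ell}
|\ell|\le Cr\,p(0)+Cr^{3/2}(\|a\|+\|b\|).
\end{equation}
By \eqref{eq:coh} again, $\ell$ has mean zero on centred spheres. We also record that
\begin{equation}\label{eq:shell}
|\{|\gamma^2-e^{-r}|\le\eta\}|\le Cs\eta/r\qquad\text{for }0\le\eta\le r .
\end{equation}

From \eqref{eq:exp} and \eqref{eq:ell} we first get $n_0(\gamma^2-u)\ge\gamma^2p^2-o(r)$. Integrating over $\Omega$ and using \eqref{eq:hyp}, we obtain
\[
\int_{\Omega\triangle B}|\gamma^2-e^{-r}|+\frac12\int_\Omega p^2=o(rs).
\]
By \eqref{eq:shell}, $|\Omega\triangle B|=o(s)$. Lemma \ref{lem:p}(a) with $E=\Omega\cap B$ then gives
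\[
D^2:=\fint_Bp^2=o(r).
\]

\emph{Conclusion}: Lemma \ref{lem:p}(b) gives $r\|b\|^2\le D^2$, and then Lemma \ref{lem:p}(a) with $E=B$ gives $p\le CD$. Hence $|\ell|\le CrD$ and $\Re w=\|b\|^2+O(D\|b\|)$, and \eqref{eq:exp} becomes
\[
n_0(\gamma^2-u)=p^2-\pi|z|^2\|b\|^2-2\gamma\Re\ell+o(1)D^2 .
\]
It follows that
\[
\int_Bu\le G(s)-(1-\kappa-o(1))sD^2,\qquad\eta:=\sup_{|z|\le L\sqrt r}|u-\gamma^2|\le C(D^2+rD).
\]
Using $|\Omega|=|B|$ and \eqref{eq:shell}, we also have
\[
\int_\Omega u-\int_Bu\le\int_{\Omega\triangle B}\big(\eta-|\gamma^2-e^{-r}|\big)\le\frac{Cs\eta^2}r\le CsD^2\Big(\frac{D^2}r+r\Big)=o(1)sD^2 .
\]
By \eqref{eq:hyp}, eventually $D=0$. Then $b=0$ and $a=0$, so $(f,g)$ is a Gaussian pair, contrary to our assumption.
\end{proof}

\subsection{Gaussians are not always optimal}

\begin{proof}[Proof of Theorem \ref{th:d}(ii)]
Let first $d=1$, and take
\[
f_\eps=\frac{\varphi+\eps h_3}{\sqrt{1+\eps^2}},\qquad g_\eps=\frac{\varphi-\eps h_3}{\sqrt{1+\eps^2}} .
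\]
Write $\sqrt\pi z=\sqrt\sigma e^{i\theta}$, so that $dz=d\sigma\,d\theta/2\pi$. Let $P(\sigma,\theta)=\frac2{\sqrt6}\sigma^{3/2}\cos3\theta$, and let $L_3=1-3\sigma+\frac32\sigma^2-\frac16\sigma^3$ be the third Laguerre polynomial. From \eqref{eq:coh} and $\langle h_3,W_zh_3\rangle=e^{-\sigma/2}L_3$ we get
\begin{equation}\label{eq:ueps}
u_\eps:=|\V_{g_\eps}f_\eps|^2=e^{-\sigma}\,\frac{(1+\eps P-\eps^2L_3)^2}{(1+\eps^2)^2}.
\end{equation}
On bounded sets this equals $e^{-\sigma}\big(1+2\eps P+\eps^2(P^2-2L_3-2)\big)+O(\eps^3)$. The angular means of $P$ and $P^2$ are $0$ and $\sigma^3/3$. Hence
\[
\int_{\{\sigma\le\tau\}}u_\eps=1-e^{-\tau}-\eps^2e^{-\tau}\big(4\tau-\tau^2+\tfrac23\tau^3\big)+O(\eps^3).
\]
For small $\eps$, the set $\Omega_{\eps,\tau}=\{\sigma\le\tau+2\eps P(\tau,\theta)\}$ is convex and has area exactly $\tau$. Replacing the disc by this set adds, up to $O(\eps^3)$, the angular mean of $2\eps^2e^{-\tau}P(\tau,\theta)^2$. This mean is $\frac23\eps^2e^{-\tau}\tau^3$. So, uniformly for bounded $\tau$,
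\begin{equation}\label{eq:cubic}
\int_{\Omega_{\eps,\tau}}u_\eps=1-e^{-\tau}+\eps^2e^{-\tau}\tau(\tau-4)+O(\eps^3).
\end{equation}
This proves the claim for $d=1$.

For $d>1$, tensor $f_\eps$ and $g_\eps$ with the Gaussian in the remaining variables. Let $\Omega$ be the set whose slice over $z'\in\C^{d-1}$ is $\Omega_{\eps,\tau}$ when $\tau=r-\pi|z'|^2>0$, and is empty otherwise. Then $|\Omega|=s$, and integrating \eqref{eq:cubic} against $e^{-\pi|z'|^2}dz'$ gives
\[
G(s)+2\eps^2se^{-r}\Big(\frac r{d+1}-2\Big)+O(\eps^3).
\]
This exceeds $G(s)$ for small $\eps$ when $r>2d+2$.
\end{proof}

\subsection{Convex sets and the Monge--Amp\`ere equation}
From now on $d=1$. By the comparison principle \cite{figalli}, $m(K)$ increases with $K$. It is invariant under translations and satisfies $m(AK)=|\det A|\,m(K)$ for invertible linear maps $A$. Hence it is continuous for the Hausdorff distance. We call $K$ \emph{smooth} if its boundary is $C^\infty$ and has positive curvature. In that case $v_K$ is smooth up to the boundary \cite{CNS}.

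If $\V_gf$ is almost supported in $\Omega$, then a superposition of the shifts $W_z$, $z\in\Omega$, has almost rank one. We shall estimate the minors of its kernel from above and from below.

Let $\Omega$ be a convex body, let $f,g$ be normalized, and set
\begin{equation}\label{eq:T}
\eps=\|\V_gf\|_{L^2(\Omega^c)},\qquad T=\int_\Omega\langle f,W_zg\rangle W_z\,dz,\qquad k(a,b)=\langle T\varphi_a,\varphi_b\rangle\quad(a,b\in\C).
\end{equation}
Then $\|T\|\le1$ and $\|T-\langle\cdot,g\rangle f\|\le\eps$, so all singular values of $T$ but the first are at most $\eps$. A direct computation gives
\begin{equation}\label{eq:ker}
\langle\varphi_a,\varphi_b\rangle=e^{\pi(a\bar b-|a|^2/2-|b|^2/2)},\qquad
\langle W_z\varphi_a,\varphi_b\rangle=\langle\varphi_a,\varphi_b\rangle\,e^{\pi(z\bar b-\bar za-|z|^2/2)} .
\end{equation}

\begin{lem}\label{lem:minor}
Let $n\ge1$, let $a_1,\dots,a_n,b_1,\dots,b_n\in\C$, and put $y=\frac1n\sum_j(b_j-a_j)$. Then
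\[
|\det[k(a_i,b_j)]|\le\eps^{n-1}e^{-\pi n\dist(y,\Omega)^2/2}.
\]
\end{lem}

\begin{proof}
Fix $\xi\in\R^2$ and let $h=\max_{z\in\Omega}\xi\cdot z$. For $t\in\C$ define
\[
T_t=\int_\Omega e^{\pi t\,\xi\cdot z}\langle f,W_zg\rangle W_z\,dz,\qquad
\Phi(t)=\det\big[\langle T_t\varphi_{a_i+\xi/2},\varphi_{b_j-\xi/2}\rangle\big].
\]
The function $\Phi$ is entire, and $|\Phi(t)|$ is at most the product of the $n$ largest singular values of $T_t$. For $\Re t\ge0$ we have $\|T_t\|\le e^{\pi h\Re t}$, so $e^{-\pi nht}\Phi(t)$ is bounded there. For imaginary $t$, the operator $T_t$ is conjugate to $T$ by a time-frequency shift, so $|\Phi(t)|\le\eps^{n-1}$. The Phragm\'en--Lindel\"of principle gives $|\Phi(1)|\le\eps^{n-1}e^{\pi nh}$.

By \eqref{eq:ker},
\[
\langle T_1\varphi_{a+\xi/2},\varphi_{b-\xi/2}\rangle=k(a,b)\,\frac{\langle\varphi_{a+\xi/2},\varphi_{b-\xi/2}\rangle}{\langle\varphi_a,\varphi_b\rangle}.
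\]
The quotient is a function of $a$ times a function of $b$, and its modulus is $e^{\pi(\xi\cdot(b-a)-|\xi|^2/2)}$. Therefore
\[
|\det[k(a_i,b_j)]|\le\eps^{n-1}e^{-\pi n(\xi\cdot y-h-|\xi|^2/2)}.
\]
It remains to take $\xi=y-y'$, where $y'$ is the point of $\Omega$ nearest to $y$.
\end{proof}

The lower bound comes from a finite-rank variant of Hardy's uncertainty principle; compare \cite{GZ} for the short-time Fourier transform.

\begin{lem}\label{lem:hardy}
Let $\K(\alpha,\beta)\not\equiv0$ be entire in $(\alpha,\bar\beta)$, and suppose that
\begin{equation}\label{eq:hardy}
|\K(\alpha,\beta)|\le\exp\Big(\frac\pi2\big(|\alpha|^2+|\beta|^2-S(\beta-\alpha)\cdot(\beta-\alpha)\big)\Big)
\end{equation}
for a real symmetric $2\times2$ matrix $S$ with $\tr S>1$. Then for every $n$ some $n\times n$ minor $\det[\K(\alpha_i,\beta_j)]$ is nonzero.
\end{lem}

\begin{proof}
Otherwise there is a nonzero minor $\det[\K(\alpha_i,\beta_j)]$ of maximal order $n\ge1$. Expanding the minors that border it, we get $\K(\alpha,\beta)=\sum_{l=1}^nF_l(\alpha)\overline{G_l(\beta)}$ with $F_l$ and $G_l$ entire. The entire function $P(t)=\det[F_l(\alpha_i-t)]\det[G_l(\beta_j+t)]$ does not vanish at $0$, and
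\[
|P(t)|=|\det[\K(\alpha_i-t,\beta_j+t)]|\le C\exp\big(\pi n(|t|^2-2St\cdot t)+C|t|\big).
\]
The mean of $\log|P|$ on $|t|=\rho$ is thus at most $\pi n(1-\tr S)\rho^2+C\rho+C$, which tends to $-\infty$. This contradicts Jensen's inequality.
\end{proof}

The Monge--Amp\`ere equation enters through the following barrier.

\begin{lem}\label{lem:U}
Let $K$ be smooth and $m_0>m(K)$. There is a convex $U\in C^\infty(\R^2)$, with bounded second and third derivatives, such that
\[
\inf\Delta U>1,\qquad-m_0\le U\le\tfrac12\dist(\cdot,K)^2 .
\]
\end{lem}

\begin{proof}
Choose $\eta>0$ with $(1+\eta)m(K)+\eta\le m_0$. Let $v=(1+\eta)v_K$ and
\[
U_0(y)=\min_{z\in K}\big(v(z)+\tfrac12|y-z|^2\big).
\]
This function is convex and $C^{1,1}$, with $0\le D^2U_0\le I$ and $\min v\le U_0\le\frac12\dist(\cdot,K)^2$.

If $y=z+\nabla v(z)$ with $z$ in the interior of $K$, and $\lambda_1,\lambda_2$ are the eigenvalues of $D^2v(z)$, then
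\[
\Delta U_0(y)=\frac{\lambda_1}{1+\lambda_1}+\frac{\lambda_2}{1+\lambda_2}=1+\frac{(1+\eta)^2-1}{(1+\lambda_1)(1+\lambda_2)}\ge1+c .
\]
For every other $y$ the minimizer $z$ lies on $\partial K$, and $y-z$ is an outer normal of length $l\ge\min_{\partial K}|\nabla v|>0$. There $U_0=\frac12\dist(\cdot,K)^2$. So, almost everywhere in this region, $\Delta U_0=1+l/(l+\rho)\ge1+c$, where $\rho$ is the radius of curvature at $z$.

It now suffices to convolve $U_0$ with an even mollifier of small support and to subtract $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Since $\Lambda$ is monotone and $m$ is continuous, we may assume that $K$ is smooth. Suppose that for some $m_1>m(K)$ and along a sequence $R\to+\infty$ there are normalized $f,g$ with $\eps\le e^{-\pi m_1R^2}$, in the notation \eqref{eq:T} with $\Omega=RK$. Fix $m_0\in(m(K),m_1)$, take $U$ from Lemma \ref{lem:U}, and set
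\[
U_R(y)=R^2U(y/R),\qquad M=\sup_{a,b}|k(a,b)|\,e^{\pi U_R(b-a)} .
\]

\emph{Size of $M$}: Lemma \ref{lem:minor} with $n=1$ gives $|k(a,b)|\le e^{-\pi\dist(b-a,\Omega)^2/2}$, so $M\le1$. Since $\V_\varphi$ is an isometry, $\|T\|$ is at most the norm of the integral operator with kernel $|k|$. We apply Schur's test, splitting at $\dist(b-a,\Omega)=R$, and get $1-\eps\le\|T\|\le CR^2\sup|k|+o(1)$. Hence
\begin{equation}\label{eq:M}
M\ge cR^{-2}e^{-\pi m_0R^2}.
\end{equation}

\emph{Limit kernel}: Choose $(a_0,b_0)$ where the function defining $M$ is at least $M/2$. Put $y_0=b_0-a_0$, $\xi=\nabla U_R(y_0)\in\C$ and
\[
\K_R(\alpha,\beta)=\frac{e^{\pi U_R(y_0)}}M\,\langle TW_{a_0}\varphi_\alpha,W_{b_0}\varphi_\beta\rangle\,e^{\frac\pi2(|\alpha|^2+|\beta|^2)}\,e^{\pi(\xi\bar\beta-\bar\xi\alpha)} .
\]
By \eqref{eq:coh}, $\K_R$ is entire in $(\alpha,\bar\beta)$. Moreover $|\K_R(0,0)|\ge1/2$ and
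\[
\frac1\pi\log|\K_R(\alpha,\beta)|\le\frac{|\alpha|^2+|\beta|^2}2-\big[U_R(y_0+\beta-\alpha)-U_R(y_0)-\xi\cdot(\beta-\alpha)\big].
\]
Along a subsequence, $D^2U_R(y_0)\to S$ with $\tr S>1$, while $D^3U_R\to0$ uniformly. By Montel's theorem we may assume that $\K_R\to\K$ locally uniformly. The limit satisfies \eqref{eq:hardy} and $\K(0,0)\ne0$.

\emph{Comparison of the minors}: Fix $n$ and take $\alpha_i,\beta_j$ as in Lemma \ref{lem:hardy}. Let $a_i=a_0+\alpha_i$, $b_j=b_0+\beta_j$ and $y=\frac1n\sum_j(b_j-a_j)$. The matrices $[\K_R(\alpha_i,\beta_j)]$ and $[k(a_i,b_j)]$ differ by factors that depend only on the row or only on the column. So for large $R$
\[
|\det[k(a_i,b_j)]|\ge c_nM^ne^{-\pi n(U_R(y_0)+\xi\cdot(y-y_0))}\ge c_nM^ne^{-\pi nU_R(y)}\ge c_nM^ne^{-\pi n\dist(y,\Omega)^2/2},
\]
where the second inequality uses the convexity of $U_R$. Lemma \ref{lem:minor} now gives $c_nM^n\le\eps^{n-1}$. By \eqref{eq:M}, letting $R\to+\infty$ yields $nm_0\ge(n-1)m_1$. This is false for large $n$.
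\end{proof}

We next maximize $m(K)$ at fixed area. The holomorphic representation used in the proof is the classical one of Lewy and J\"orgens \cite{jorgens}. For a triangle, $v_K$ is, up to normalization, the surface tension of lozenge tilings \cite{KOS}, although we shall not need this fact.

\begin{prop}\label{prop:iso}
Every convex body $K\subset\R^2$ satisfies $2\pi m(K)\le\cc|K|$, and the inequality is strict unless $K$ is a triangle.
\end{prop}

\begin{proof}
For a closed Lipschitz curve $z(\theta)=(x(\theta),y(\theta))$, $\theta\in\R/2\pi\mathbb Z$, with Fourier coefficients $c_n$, let
\[
J(z)=\iint\det\big(z'(\theta),z'(\theta')\big)\Cl(\theta'-\theta)\,d\theta\,d\theta'=2\pi^2\sum_{n\ge1}\big(|c_n|^2-|c_{-n}|^2\big).
\]
For fixed $x$, this expression is linear in $y$.

\emph{A formula for $m(K)$}: Let $K$ be smooth, and translate it so that $v=v_K$ is minimal at $0$. Put $\xi=\nabla v(z)$, $X=(z+\xi)/2$ and $\overline Y=(z-\xi)/2$. The map $z\mapsto X$ is an orientation-preserving diffeomorphism of $K$ onto a smooth closed Jordan domain. The differential of $\overline Y$ with respect to $X$ is $(I-D^2v)(I+D^2v)^{-1}$. This matrix is symmetric, and it has trace zero because $\det D^2v=1$. So $Y$ is a holomorphic function of $X$.

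By means of a Riemann map we regard $X$ and $Y$ as holomorphic functions on the unit disc, smooth up to the boundary and vanishing at $0$. Then
\[
z\cdot\xi=|X|^2-|Y|^2,\qquad d(2v-z\cdot\xi)=\xi\cdot dz-z\cdot d\xi=2\Re(X\,dY-Y\,dX).
\]
Hence $2v-z\cdot\xi$ is harmonic. Since $v=0$ on the boundary, the mean value property gives $2m(K)=\fint(|X|^2-|Y|^2)\,d\theta$. The boundary values $z(\theta)=(X+\overline Y)(e^{i\theta})$ parametrize $\partial K$ counterclockwise, and we have shown that
\begin{equation}\label{eq:J}
J(z)=4\pi^2m(K).
\end{equation}

\emph{Triangles}: Suppose that $z(\theta)$ runs monotonically and counterclockwise around a triangle of area $1$, with side vectors $e_1,e_2,e_3$. Then $z'\,d\theta=\sum_ie_i\,d\nu_i$ for three probability measures $\nu_i$, and $\det(e_i,e_{i+1})=2$. Hence
\[
J(z)=4\iiint\big[\Cl(\theta_2-\theta_1)+\Cl(\theta_3-\theta_2)+\Cl(\theta_1-\theta_3)\big]\,d\nu_1\,d\nu_2\,d\nu_3 .
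\]
The bracket vanishes when two of the angles coincide. At any other critical point the three differences have the same value of $|\sin(\cdot/2)|$, so they all equal $2\pi/3$ or all equal $-2\pi/3$. The maximum is therefore attained only when all three equal $2\pi/3$, and
\begin{equation}\label{eq:Jtri}
J(z)\le12\Cl(2\pi/3)=2\pi\cc .
\end{equation}
It also follows that, if $J\to2\pi\cc$ along a sequence of such curves, then every weak limit of $(\nu_1,\nu_2,\nu_3)$ consists of Dirac masses at three distinct points.

\emph{Decomposition into triangles}: After an affine map, any convex body has the form
\[
K=\{0\le x\le1,\ -y_-(x)\le y\le y_+(x)\},
\]
with $y_\pm$ concave, continuous and zero at $0$ and $1$. For $t\in(0,1)$, let $\tau_t$ be the tent function on $[0,1]$ with height $2$ at $t$. Then $y_\pm=\int\tau_t\,d\lambda_\pm(t)$, where $\lambda_\pm=-\frac12t(1-t)y_\pm''$ are positive measures whose total masses add up to $|K|$.

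Let $K$ be smooth and let $z(\theta)$ be as in \eqref{eq:J}. Define $z_{t,+}(\theta)$ to be $(x(\theta),\tau_t(x(\theta)))$ on the upper arc and $(x(\theta),0)$ on the lower arc. Define $z_{t,-}$ in the same way, with $-\tau_t$ on the lower arc and $0$ on the upper arc. These curves parametrize triangles of area $1$. By linearity in $y$ and \eqref{eq:Jtri},
\begin{equation}\label{eq:dec}
4\pi^2m(K)=\sum_\pm\int J(z_{t,\pm})\,d\lambda_\pm(t)\le2\pi\cc|K| .
\end{equation}
The inequality for general $K$ follows by continuity.

\emph{Equality}: Suppose that $K$ gives equality. Approximate it by smooth bodies normalized in the same way; the corresponding measures converge to $\lambda_\pm$ vaguely on $(0,1)$. Along a subsequence, the probability measures $|x'(\theta)|\,d\theta$ on the upper and lower arcs converge to measures $\sigma_+$ and $\sigma_-$ on the circle.

Let $t\in(0,1)$ lie in the support of $\lambda_+$. By \eqref{eq:dec}, there are $t_j\to t$ such that $J(z_{t_j,+})\to2\pi\cc$ along the approximating sequence. Hence $\sigma_-$ is a Dirac mass, say at $\theta_0$, and $\sigma_+$ has mass $1-t$ at $\theta_0+2\pi/3$ and mass $t$ at $\theta_0+4\pi/3$. This determines $t$. By the symmetric statement for $\lambda_-$, it also forces $\lambda_-=0$. So one of the measures $\lambda_\pm$ is a single atom and the other vanishes, which means that $K$ is a triangle.
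\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}(i) and (iii)]
Part (iii) follows from Theorem \ref{th:C} and Proposition \ref{prop:iso}.

Suppose that (i) fails for some $\eta$ along convex sets $\Omega_j$ with $R_j^2=|\Omega_j|\to+\infty$. The function $\Lambda$ is invariant under translations and under $SL(2,\R)$. By the theorems of John and Blaschke we may therefore assume that $\Omega_j/R_j$ converges to a convex body of area $1$. Choose a convex body $K$ that contains the limit in its interior and has $\cc|K|<\cc+\eta$. Then $\Omega_j\subset R_jK$ for large $j$, which contradicts Theorem \ref{th:C} and Proposition \ref{prop:iso}.
\end{proof}

\subsection{A window adapted to a triangle}
We use the dilogarithm $\Li_2(w)=\sum_{n\ge1}w^n/n^2$ and the Bloch--Wigner function $\mathcal D(w)=\Im\Li_2(w)+\arg(1-w)\log|w|$. The latter satisfies $\mathcal D(1-w)=-\mathcal D(w)$ and $\mathcal D(e^{i\theta})=\Cl(\theta)$, see \cite{zagier}. Our window is an elementary substitute for Faddeev's quantum dilogarithm \cite{faddeev}, which is reproduced by the Fourier transform up to a chirp.

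\begin{proof}[Proof of Theorem \ref{th:B}(ii)]
Let $N=2|\Omega|$. Triangles of equal area are equivalent under the symmetries, so we may take
\[
\Omega=\{x\ge0,\ |\omega|\le N(1-x)/2\}.
\]

\emph{The window}: In the strip $|\Re t|<1$ consider the holomorphic function
\begin{equation}\label{eq:H}
H(t)=\frac{N^{Nt}}{\Gamma(1+Nt)}\exp\Big(-N\int_0^t\log\frac{2\sin\pi\tau}{\tau}\,d\tau\Big),
\end{equation}
which is real on the real axis. We take, without normalizing,
\[
f=H\chi_{[-1/6,5/6]},\qquad g(t)=f(-t),\qquad f_1(t)=f(t)e^{-\pi iN(t^2-t)/2}.
\]
Let $\psi(t)=\Cl(2\pi t)/2\pi$. This function is odd and $1$-periodic. It increases on $[-\frac16,\frac16]$, decreases on $[\frac16,\frac56]$, and has maximum $\psi(\frac16)=\cc/8$. Let $\psi_0$ equal $\psi$ on $[-\frac16,\frac16]$ and $\pm\cc/8$ for $\pm t\ge\frac16$. Then $\psi_0$ is odd and nondecreasing, so
\begin{equation}\label{eq:odd}
\psi_0(t)+\psi_0(t')\le0\qquad\text{whenever }t+t'\le0 .
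\end{equation}

Stirling's formula and the reflection formula give $|1/\Gamma(1+\zeta)|\le C|e^{\zeta-\zeta\log\zeta}|$ for $0\le\arg\zeta\le\pi$. Also, for $\Im\tau>0$,
\[
\log(2\sin\pi\tau)=\tfrac{\pi i}2-\pi i\tau+\log(1-e^{2\pi i\tau}).
\]
Hence, in the closed upper half of the strip,
\begin{equation}\label{eq:Hb}
\big|H(t)e^{-\pi iN(t^2-t)/2}\big|\le C\exp\Big(\frac N{2\pi}\Im\Li_2(w)\Big),\qquad w=e^{2\pi it}.
\end{equation}
In particular $|H|\le Ce^{N\psi}$ on the real axis. Near $t=1/6$, Stirling's formula gives $H\ge cN^{-1/2}e^{N\psi}$. Therefore
\begin{equation}\label{eq:f}
\int|f(t)|^2e^{-2N\psi_0(t)}\,dt\le C,\qquad cN^{-3/2}e^{\cc N/4}\le\|f\|_2^2\le Ce^{\cc N/4}.
\end{equation}

\emph{The Fourier transform of $f_1$}: We claim that
\begin{equation}\label{eq:f1}
\int|\widehat{f_1}(\omega)|^2e^{-2N\psi_0(\omega/N)}\,d\omega\le CN^3 .
\end{equation}
Write $\omega=N\nu$. The range $\nu\ge1/6$ is covered by Plancherel's theorem and \eqref{eq:f}. For the other values we move the path of integration into the upper half-plane. By \eqref{eq:Hb}, the integrand defining $\widehat{f_1}(N\nu)$ is bounded there by $Ce^{NE(w)}$, where
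\[
E(w)=\frac{\Im\Li_2(w)}{2\pi}-\nu\log|w| .
\]
In polar coordinates $w=\rho e^{i\theta}$,
\[
\rho\,\partial_\rho E=-\frac{\arg(1-w)}{2\pi}-\nu,\qquad\partial_\theta E=-\frac{\log|1-w|}{2\pi}.
\]
For $0<|\nu|\le1/6$, the point $w_\nu=1-e^{-2\pi i\nu}$ lies in the closed unit disc and is critical for $E$. Its critical value is $E(w_\nu)=\mathcal D(w_\nu)/2\pi=\psi(\nu)$.

Let $0<\nu<1/6$. Go up from $-1/6$ to the height at which $|w|=|w_\nu|$, then across, and then down to $5/6$. By the formula for $\partial_\theta E$, the maximum of $E$ on the circle $|w|=|w_\nu|$ is at $w_\nu$. On the vertical sides $\arg(1-w)\ge0$, so $E$ increases with the height. Thus $E\le\psi(\nu)$ on the whole path, whose length is at most $C|\log\nu|$. We get
\[
|\widehat{f_1}(N\nu)|\le C|\log\nu|\,e^{N\psi(\nu)}.
\]

Let $-1/6\le\nu<0$. Then $\arg w_\nu=-2\pi t_\nu$, where $t_\nu=\frac14-\frac{|\nu|}2\in[\frac16,\frac14)$. We use the polygonal path with vertices
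\[
-\tfrac16,\quad-t_\nu,\quad-t_\nu+iN,\quad1-t_\nu+iN,\quad1-t_\nu,\quad\tfrac56 .
\]
Both vertical sides are mapped into the ray through $w_\nu$. On this ray $\arg(1-w)$ increases with $\rho$, so $E\le E(w_\nu)=\psi(\nu)$. On the real segments, $E=\psi(t)\le\psi(-t_\nu)$, which is the value at the foot of the vertical sides. On the top side, $E$ differs by $O(e^{-2\pi N})$ from its value at the corners. Hence
\[
|\widehat{f_1}(N\nu)|\le CNe^{N\psi(\nu)}.
\]

Let $\nu<-1/6$. We use the path for $\nu=-1/6$, which has no real segments. The integrand carries the additional factor $e^{-2\pi N(|\nu|-1/6)\Im t}$, so
\[
|\widehat{f_1}(N\nu)|\le\frac{CN}{1+|\nu|}\,e^{-\cc N/8}.
\]
The three bounds prove \eqref{eq:f1}.

\emph{Energy outside the triangle}: By Plancherel's theorem in $\omega$, \eqref{eq:odd} and \eqref{eq:f},
\[
\int_{\{x<0\}}|\V_gf|^2=\iint_{t+t'<0}|f(t)|^2|f(t')|^2\,dt\,dt'\le C .
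\]
With $g_1(t)=f_1(-t)$ we have $|\V_{g_1}f_1(x,\omega)|=|\V_gf(x,\omega-N(1-x)/2)|$. So Plancherel's theorem in $x$, \eqref{eq:odd} and \eqref{eq:f1} give
\[
\int_{\{\omega<-N(1-x)/2\}}|\V_gf|^2=\iint_{\omega+\omega'<0}|\widehat{f_1}(\omega)|^2|\widehat{f_1}(\omega')|^2\,d\omega\,d\omega'\le CN^6 .
\]
Since $f$ and $g$ are real, $|\V_gf|$ is even in $\omega$, and the same bound holds on $\{\omega>N(1-x)/2\}$. These three half-planes cover $\Omega^c$. Dividing by $\|f\|_2^2\|g\|_2^2\ge cN^{-3}e^{\cc N/2}$, we obtain $1-\Lambda(\Omega)\le CN^9e^{-\cc N/2}$.
\end{proof}

\section{Some corollaries}\label{sec:cor}

For concentrated weights, the optimal estimates of \cite{NT2} hold for every window.

\begin{cor}
Let $g\in L^2(\R^d)$ be normalized and let $F\in L^1(\R^{2d})$.
\begin{enumerate}
\item[(i)] If $|\{F\ne0\}|\le s_d$, then $\|L_{F,g}\|\le\int_0^{+\infty}G(|\{|F|>t\}|)\,dt$.
\item[(ii)] If $\|F\|_\infty\le A$ and $\|F\|_1\le sA$ with $s\le s_d$, then $\|L_{F,g}\|\le A\,G(s)$.
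\end{enumerate}
Both estimates are attained with $g=\varphi$.
\end{cor}

\begin{proof}
By the Cauchy--Schwarz inequality, $\|L_{F,g}\|\le\sup_{\|f\|_2=1}\int|F||\V_gf|^2$. We apply Theorem \ref{th:d}(i), together with the layer cake representation for (i) and the bathtub principle for (ii). For $f=g=\varphi$, equality holds in (i) for nonnegative radially decreasing weights, and in (ii) for $F=A\chi_B$.
\end{proof}

In contrast with Theorem \ref{th:lieb}, two Lebesgue constraints are already enough to make the Gaussian window non-optimal.

\begin{cor}
Let $d=1$ and $p\in(1,+\infty)$. For every sufficiently large $q<+\infty$ there are a weight $F\in L^p\cap L^q$ and a normalized Schwartz window $g$ such that
\[
\|L_{F,g}\|>\sup\big\{\|L_{\tilde F,\varphi}\|:\ \|\tilde F\|_p\le\|F\|_p,\ \|\tilde F\|_q\le\|F\|_q\big\}.
\]
\end{cor}

\begin{proof}
We use one of the optimal distribution functions found in \cite{riccardi}, namely
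\[
\mu(t)=\max\{-\log(e^{-4}t^{p-1}+t^{q-1}),0\},
\]
which vanishes for $t\ge1$. For each $t$, the value $\mu(t)$ maximizes $G(\sigma)-(e^{-4}t^{p-1}+t^{q-1})\sigma$ over $\sigma\ge0$. So if $F$ has distribution function $\mu$, then by \eqref{eq:NT2} the supremum in the statement is at most $\int_0^1G(\mu(t))\,dt$.

The function $u_\eps$ in \eqref{eq:ueps} is real-analytic and nonconstant, so its level sets are null. Let $F_\eps\ge0$ be the weight for which $\{F_\eps>t\}$ is the super-level set of $u_\eps$ of measure $\mu(t)$. Then
\[
\|L_{F_\eps,g_\eps}\|\ge\int F_\eps u_\eps=\int_0^1I_\eps(\mu(t))\,dt,\qquad\text{where}\quad I_\eps(\tau)=\max_{|\Omega|=\tau}\int_\Omega u_\eps .
\]
Testing with centred discs shows that $I_\eps(\tau)\ge G(\tau)-C\eps^2$ for all $\tau$. Fatou's lemma and \eqref{eq:cubic} therefore give
\[
\liminf_{\eps\to0}\frac1{\eps^2}\int_0^1\big(I_\eps(\mu)-G(\mu)\big)\,dt\ge\int_0^1e^{-\mu}\mu(\mu-4)\,dt .
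\]
As $q\to+\infty$ we have $\mu(t)\to4-(p-1)\log t>4$ on $(0,1)$, and the last integrand stays bounded. So the last integral is positive for large $q$, and it suffices to take $F=F_\eps$ and $g=g_\eps$ with $\eps$ small.
\end{proof}

\end{document}
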